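\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}}
\newcommand{\qed}{\hfill\mbox{\rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\qed\vspace{1ex}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\Lip}{\operatorname{Lip}}
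\newcommand{\eps}{\epsilon}

\title{Positive Lyapunov Exponents and Invariant Measures for Interval Maps with Quasi-Periodic Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a form of Jakobson's theorem for interval maps with critical points driven by a Diophantine rotation. Suppose that the unforced map is Collet--Eckmann with subexponential recurrence. Then for almost every smooth forcing function, in the sense of prevalence, and for most small amplitudes, the forced map has a positive Lyapunov exponent almost everywhere and an absolutely continuous invariant probability measure. For typical rotations with two or more frequencies, the forcing may be real analytic. We also prove exponential decay of correlations along fibres, and positivity of the metric entropy for the quasi-periodically forced standard map.
\end{abstract}

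\section{Introduction and statement of results}

Chaos in the quadratic family can be destroyed by arbitrarily small perturbations, yet by Jakobson's theorem~\cite{Jak} it occurs for a set of parameters of positive measure. It is known to survive when the map is driven by a source that is itself chaotic: independent noise~\cite{BV,BY,Shen}, an expanding circle map as in the work of Viana~\cite{Viana}, or an iterate of another chaotic quadratic map~\cite{Gao,Schn}. In this paper the source is a rotation. We study
\begin{equation}\label{eq-F}
F_\phi(\theta,x)=(\theta+\omega,\ f(x)+\phi(\theta)),\qquad \theta\in\T^k,
\end{equation}
where $f$ is an interval map with critical points.

These maps have been explored numerically since the 1980s, and the experiments show large chaotic regions in parameter space~\cite{FKP,Kaneko}. Rigorous work has concentrated on attractors with negative exponent; see for instance Bjerkl\"ov~\cite{Bj}. Ara\'ujo \& Solano~\cite{AS} construct absolutely continuous invariant measures over very general bases, but positivity of the exponent is one of their hypotheses. We know of no earlier proof that the exponent of~\eqref{eq-F} is positive for a non-negligible set of forcings. The difficulty is that there is a continuum of critical orbits, so close returns to the critical set cannot be removed by excluding parameters. Viana controls such returns using the randomness of the base, and a rotation provides none.

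We solve this problem for typical forcing functions. Our starting point is the method of Luzzatto \& Melbourne~\cite{LM}, which builds on~\cite{ALV,Rychlik}. They induce over binding periods and use only that the variation of the inverse derivative of the induced map is summable, even against weights that grow with the return time. No Markov structure is involved, and for this reason the method tolerates an arbitrary time-dependent perturbation. We combine it with a doubling argument that carries estimates from independent noise over to quasi-periodic forcing.

The hypotheses are given in \S\ref{sub-defs} and the results in \S\S\ref{sub-exp}--\ref{sub-std}. The proofs are outlined in \S\ref{sub-strategy}.

\subsection{Interval maps with quasi-periodic forcing}\label{sub-defs}

Let $I=[0,1]$ and let $f:I\to(0,1)$ be $C^2$, with critical set $\cC=\{f'=0\}$. Write $d(x)$ for the distance from $x$ to $\cC$. For $c\in\cC$ put $D_n=|(f^n)'(fc)|$ and $d_n=d(f^nc)$.

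\begin{description}
\item[(A1) Quadratic critical points.]
\emph{$\cC$ is a nonempty finite subset of $(0,1)$ on which $f''\ne0$.}
\item[(A2) Expansion outside critical neighbourhoods.]
\emph{There is $\kappa\in(0,1]$, and for each small $\delta>0$ there is $C_\delta>0$, with the following property. If $d(f^jx)>\delta$ for $0\le j<n$, then $|(f^n)'(x)|\ge C_\delta^{-1}e^{n/C_\delta}$. If in addition $d(f^nx)\le\delta$, then $|(f^n)'(x)|\ge\kappa$.}
\item[(A3) Growth and recurrence of critical orbits.]
\emph{There are $C,\lambda_0>0$ such that every $c\in\cC$ satisfies $D_n\ge C^{-1}e^{\lambda_0n}$ for all $n$, and $n^{-1}\log d_n\to0$.}
\end{description}
For uniqueness and decay of correlations we add:
\begin{description}
\item[(A4) Mixing.]
\emph{There is a nontrivial interval $J_0$ such that, for every nontrivial interval $J\subset I$, we have $f^nJ\supset J_0$ for all large $n$.}
\end{description}

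The main example is $f_a(x)=a-x^2$, $1<a<2$. We restrict it to $[-b,b]$, where $b$ is midway between $a$ and $\frac12(1+\sqrt{1+4a})$, and rescale. By Avila \& Moreira~\cite{AM}, (A3) holds for almost every $a$ for which $f_a$ has no attracting cycle. Condition (A2) then follows from~\cite{Mane} and~\cite[Theorem~1.3]{BS}, as noted in~\cite{LM}. Condition (A4) holds if $f_a$ is moreover not renormalisable.

We use the maximum norm on $\Z^k$ and the corresponding distance $\|\cdot\|$ on $\T^k=\R^k/\Z^k$. Throughout, the rotation by $\omega$ is ergodic and satisfies
\begin{equation}\label{eq-dio}
\|n\omega\|\ge c_\omega n^{-\rho}\quad\text{for all }n\ge1,
\end{equation}
for some $c_\omega,\rho>0$. Almost every $\omega$ has these properties for every $\rho>1/k$.

Fix $0<\beta<1/\rho$, and let $\cG_\beta$ be the Banach space of functions $\phi:\T^k\to\R$ with
\[
\|\phi\|_\beta=\sum_{l\in\Z^k}|\hat\phi(l)|e^{|l|^\beta}<\infty.
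\]
Its elements are $C^\infty$, and they are entire if $\beta>1$. In \S\ref{sub-gauss} we construct a centred Gaussian probability measure $\PP$ on $\cG_\beta$, depending only on $\omega$ and $\beta$. The letter $\psi$ denotes a random function with law $\PP$. Lebesgue measure is always denoted by $m$, and $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\subsection{Statement of results: Exponents and invariant measures}\label{sub-exp}

Write $F_\phi^n(\theta,x)=(\theta+n\omega,f_\theta^nx)$.

\begin{defn}
The map $F_\phi$ is \emph{stochastic} if it sends $\T^k\times I$ into itself, has an absolutely continuous invariant probability measure, and there is $\chi>0$ such that
\[
\liminf_{n\to\infty}\tfrac1n\log|(f_\theta^n)'(x)|\ge\chi\quad\text{for Lebesgue almost every }(\theta,x).
\]
\end{defn}

\begin{thm}\label{thm-main}
Assume (A1)--(A3), and let $\phi_0:\T^k\to\R$ be any Lipschitz function.
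\begin{itemize}
\item[(a)] For every $N$, the map $F_{\eps(\phi_0+\psi)}$ is stochastic with probability $1-O(\eps^N)$ as $\eps\to0^+$.
\item[(b)] For $\PP$-almost every $\psi$, the function $\phi=\phi_0+\psi$ satisfies, for every $N$,
\[
m\{\eps\in(0,\eps_0):F_{\eps\phi}\text{ is not stochastic}\}=O(\eps_0^N)\quad\text{as }\eps_0\to0.
\]
\end{itemize}
The lower bound $\chi$ depends only on $f$.
\end{thm}

\begin{rmk}\label{rmk-main}
(1) Since $\phi_0$ is arbitrary, the conclusion of (b) is \emph{prevalent}~\cite{HSY} in $\cG_\beta$ and in $C^r(\T^k)$ for $1\le r\le\infty$. If $k\ge2$, then for almost every $\omega$ we may take $\beta>1$, so it is also prevalent among real functions holomorphic in a given strip.

\noindent(2) The conclusion of (b) holds almost surely for the series
\[
\phi(\theta)=\sum_{l\in\Z^k}e^{-|l|^\beta}(X_l\cos2\pi l\cdot\theta+X_l'\sin2\pi l\cdot\theta)
\]
with independent standard normal coefficients; see \S\ref{sub-gauss}. The coefficients are drawn once, and the resulting dynamical system is deterministic.

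\noindent(3) We prove nothing about a single prescribed forcing such as $\cos2\pi\theta$. For $k=1$ we reach every Gevrey class $\beta<1$ (for almost every $\omega$), but not the analytic class.
\end{rmk}

\begin{cor}
Let $\phi_0$ be Lipschitz and $\phi=\phi_0+\psi$. The following holds for $\PP$-almost every $\psi$. For almost every $a\in(1,2)$ such that $f_a$ has no attracting cycle, the map
\[
(\theta,x)\mapsto(\theta+\omega,\ a-x^2+\eps\phi(\theta))
\]
is stochastic for a set of $\eps>0$ with density one at $0$. In particular, the stochastic parameters $(a,\eps)$ form a set of positive area.
\end{cor}

\begin{proof}
Being stochastic is a Suslin condition on $(a,\eps,\psi)$, hence measurable. Apply Theorem~\ref{thm-main}(b) and Fubini's theorem. The values of $a$ in question have positive measure by~\cite{Jak}.
\end{proof}

\subsection{Statement of results: Decay of correlations}

The rotation factor prevents $F_\phi$ from being mixing. Along the fibres, however, memory is lost exponentially fast.

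\begin{thm}\label{thm-decay}
Assume (A1)--(A4). Then Theorem~\ref{thm-main} remains true when the following properties are added to the definition of a stochastic map.
\begin{itemize}
\item[(a)] The absolutely continuous invariant probability measure $d\mu=h_\theta(x)\,dx\,d\theta$ is unique and ergodic, and its basin has full Lebesgue measure.
\item[(b)] There are $c>0$, depending only on $f$, and $M\in L^1(\T^k)$ such that
\[
\Bigl|\int_Iv\;w\circ f_\theta^n\,dm-\int_Iv\,dm\int_Iw\,h_{\theta+n\omega}\,dm\Bigr|
\le M(\theta)\|v\|_{\Lip}|w|_\infty e^{-cn}
\]
for almost every $\theta$, all Lipschitz $v$, all $w\in L^\infty$ and all $n\ge1$.
\end{itemize}
\end{thm}

\subsection{Statement of results: The standard map}\label{sub-std}

The doubling argument is not confined to one-dimensional fibres. Consider the volume-preserving map of $\T^k\times\T^2$ given by
\[
S_{K,\phi}(\theta,x,y)=(\theta+\omega,\ 2x-y+K\sin2\pi x+\phi(\theta),\ x).
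\]

\begin{thm}\label{thm-std}
Let $0\le p<\frac12$ and $0<\chi<1-2p$, and let $\phi_0$ be $C^2$. For $\PP$-almost every $\psi$, and all $K\ge1$ outside a set of finite Lebesgue measure, the top Lyapunov exponent of $S_{K,K^{-p}(\phi_0+\psi)}$ is at least $\chi\log K$ almost everywhere.
\end{thm}

By Pesin's formula, the metric entropy is then at least $\chi\log K$. Estimates of this kind were obtained by Berger \& Carrasco~\cite{BeCa} for driving by an Anosov map, and by Blumenthal, Xue \& Young~\cite{BXY} for independent noise, whose amplitude may be far smaller than ours. Theorem~\ref{thm-std} makes no assertion about the unforced map.

\subsection{Strategy of the proofs}\label{sub-strategy}

The results for interval maps all follow from one exponential moment, which measures recurrence to $\cC$. We first bound this moment when the perturbation is an arbitrary sequence of size $\nu$ blurred by independent noise of the much smaller size $\nu^{5/4}$. Here we follow~\cite{LM}: the induced transfer operator is split according to the return time, and a weight growing with the binding period is absorbed by summable variation. As in~\cite{BV,BY}, the noise is needed only at the deepest returns.

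Next we write $\psi=\sum\sigma_j\psi_j$, where $\psi_j$ is exactly white noise along any $2^j$ consecutive points of an orbit of the rotation. We reveal the $\psi_j$ one at a time. The part not yet revealed lets us glue two orbit segments into one of twice the length, at a cost polynomial in $1/\sigma_j$. The total cost per unit time is of order $\sum2^{-j}\log(1/\sigma_j)$, and this series can be made to converge because $\beta\rho<1$.

This second step has several precedents. Randomising the sampling function is a device used for quasi-periodic Schr\"odinger operators by Chan~\cite{Chan} and Chulaevsky~\cite{Chu}. The series for $\psi$ resembles a finite range decomposition~\cite{BGM}. The reuse of randomness at each doubling recalls Nisan's pseudorandom generator~\cite{Nisan}, and fractional moments are used as in~\cite{AiM}.

Section~\ref{sec-bind} constructs the induced map and Section~\ref{sec-noise} treats independent noise. Section~\ref{sec-qp} contains the doubling argument. Theorems~\ref{thm-main} and~\ref{thm-decay} are proved in Section~\ref{sec-decay}, and Theorem~\ref{thm-std} in Section~\ref{sec-std}.

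\section{Binding periods and the induced map}\label{sec-bind}

The construction below adapts~\cite{ALV,LM} to perturbed orbits; binding periods go back to~\cite{BC}. Let $\xi=(\xi_t)_{t\ge0}$ be any sequence with $|\xi_t|\le\nu$, where $\nu$ is small enough that each $f+\xi_t$ maps $I$ into itself. Put
\[
f_\xi^n=(f+\xi_{n-1})\circ\dots\circ(f+\xi_0),\qquad x_t=f_\xi^tx,
\]
and write $\xi^{(t)}=(\xi_t,\xi_{t+1},\dots)$. In Sections~\ref{sec-bind} and~\ref{sec-noise}, the constants $C,C_0,C_1,C_2$ depend only on $f$. By (A1),
\begin{equation}\label{eq-nondeg}
C_0^{-1}d(x)\le|f'(x)|\le C_0d(x),\qquad
\Bigl|\frac{f'(y)}{f'(x)}-1\Bigr|\le C_0\frac{|y-x|}{d(x)}.
\end{equation}

For $c\in\cC$ and an integer $r\ge1$, define
\begin{align*}
b=b(c,r)&=\min\{n\ge1:D_n\ge e^{7r/4}\},\\
J_{c,r}&=\{y\in I:|y-fc|\le(1+|f''|_\infty)e^{-2r}\}.
\end{align*}
If $|x-c|\le e^{-r}$ and $\nu\le e^{-2r}$, then $x_1\in J_{c,r}$.

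\begin{prop}\label{prop-bind}
There is $C_1$ such that the following hold whenever $r$ is large, $\nu\le e^{-2r}$ and $x_1\in J_{c,r}$.
\begin{itemize}
\item[(a)] For $1\le j\le b$, we have $d(x_j)\ge\frac12d_j$ and $\prod_{i=1}^j|f'(x_i)|\ge\frac12D_j$.
\item[(b)] $b\le C_1r$ and $\prod_{j=1}^bd(x_j)^{-1}\le e^{C_1r}$.
\item[(c)] The map $G:x_1\mapsto x_{b+1}$ is monotone on $J_{c,r}$, and there
$\sup|1/G'|+\var|1/G'|\le C_1e^{-7r/4}$.
\end{itemize}
\end{prop}

\begin{proof}
By (A3), $b=O(r)$ and $e^{-r/4}\sum_{j\le b}d_j^{-1}\to0$ as $r\to\infty$. Set $u_j=|x_j-f^jc|$. By~\eqref{eq-nondeg},
\[
\frac{u_{j+1}}{D_j}\le\frac{u_j}{D_{j-1}}\Bigl(1+C_0\frac{u_j}{d_j}\Bigr)+\frac{e^{-2r}}{D_j}.
\]
Let $C'=2(1+|f''|_\infty+\sum_{i\ge1}D_i^{-1})$. We claim that $u_j\le C'e^{-2r}D_{j-1}$ for $1\le j\le b$. This is clear for $j=1$. If it holds up to $j<b$, then $u_i\le C'e^{-r/4}$ for $i\le j$, by the definition of $b$. Hence $\prod_{i\le j}(1+C_0u_i/d_i)\le2$ for large $r$, and the recursion gives the claim for $j+1$.

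Thus $\sum_{j\le b}u_j/d_j\to0$ uniformly, and (a) follows from~\eqref{eq-nondeg}. Also $\prod_{j\le b}d(x_j)\ge\frac12C_0^{-b}D_b$, which gives (b). Finally, the image of $J_{c,r}$ under $x_1\mapsto x_j$ has length at most $2C'e^{-r/4}$. So $\var\log|G'|\le Ce^{-r/4}\sum_{j\le b}d_j^{-1}\le1$. Together with (a), this proves (c).
\end{proof}

Fix a large integer $r_0$. The requirements on it, which appear in the next two proofs, involve only constants independent of $r_0$. Put $\delta=\frac12e^{-r_0}$, and use the \emph{unperturbed} map to define
\[
\ell(x)=\min\{j\ge0:d(f^jx)\le\delta\}.
\]
By (A2) we can fix $q$ such that $|(f^q)'|\ge16$ on $\{\ell\ge q\}$. For small $\nu$ we then have $|f_\xi^j-f^j|\le\delta/2$ for $j\le q$, and
\begin{equation}\label{eq-free}
|(f_\xi^q)'|\ge8\ \text{ on }\{\ell\ge q\},\qquad
|(f_\xi^j)'|\ge\kappa/2\ \text{ on }\{\ell=j\},\quad j<q.
\end{equation}
Each of these sets is a finite union of intervals that do not depend on $\xi$.

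Let $R$ be the largest integer with $\nu\le e^{-2R}$. For $c\in\cC$ put
\[
I_{c,r}=\{e^{-r-1}<|x-c|\le e^{-r}\}\quad(r_0\le r<R),\qquad I_{c,R}=\{|x-c|\le e^{-R}\}.
\]
If $\ell(x)\ge q$, set $\tau=q$; we call $x_0,\dots,x_\tau$ a \emph{free step}. Otherwise $x_\ell$ lies in a unique $I_{c,r}$, and we set $\tau=\ell+1+b(c,r)$; this is a \emph{step of depth $r$}. The induced map is $x\mapsto x_\tau$. Starting again from $x_\tau$ with the sequence $\xi^{(\tau)}$, we divide the whole orbit into steps.

Recurrence is measured using a further integer $r_1\ge r_0$. Define
\[
\Lambda(x)=1_{\{d(x)\le e^{-r_1}\}}\log d(x)^{-1},\qquad \Lambda_n=\sum_{t=0}^{n-1}\Lambda(x_t).
\]
Then $d\ge e^{-r_1-\Lambda}$. We always take $\nu$ so small that $R\ge r_1$.

\begin{prop}\label{prop-exp}
There are $C>0$ and $\lambda\in(0,1)$, independent of $r_1$ and $\nu$, such that
$|(f_\xi^n)'(x)|\ge C^{-1}e^{-r_1}e^{\lambda n-\Lambda_n}$ for all $x$ and $n$.
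\end{prop}

\begin{proof}
Take $\lambda=\min\{\lambda_0,\frac12(q+C_1)^{-1}\}$. Along a free step the derivative is at least $8\ge e^{\lambda\tau}$. Along a step of depth $r$ it is at least
\[
\tfrac14\kappa C_0^{-1}d(x_\ell)e^{7r/4}\ge d(x_\ell)e^{1+3r/2},
\]
provided $r_0$ is large. The right side is at least $e^{r/2}$ if $r<R$, and at least $e^{r/2-\Lambda(x_\ell)}$ if $r=R$. Moreover $r/2\ge\lambda\tau$, since $\tau\le q+C_1r$.

There remains a final incomplete step, consisting of $j$ iterates. If $j\le\min\{\ell,q\}$, these iterates stay at distance at least $\delta/2$ from $\cC$, so the derivative is at least $C^{-1}e^{\lambda j}$. Otherwise, by Proposition~\ref{prop-bind}(a) and (A3), it is at least $C^{-1}d(x_\ell)e^{\lambda j}\ge C^{-1}e^{-r_1}e^{\lambda j-\Lambda(x_\ell)}$. Multiplying the estimates completes the proof.
\end{proof}

\section{Recurrence estimates for independent noise}\label{sec-noise}

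In this section functions are extended by zero to $\R$. We write $\var$ for the variation over $\R$, and $\var_a$ for the variation over the interior of an interval $a$. Thus $|v|_1\le|v|_\infty\le\frac12\var v$ for $v$ supported in $I$.

\begin{prop}\label{prop-noise}
There is $\eta\in(0,\frac12)$, depending only on $f$, with the following property. For every $\gamma\in(0,1)$ there is $r_1$ such that, for all small $\nu$,
\[
\E\int_Ie^{\eta\Lambda_n}\,dx\le3e^{\gamma n}\quad\text{for all }n\ge1,
\]
whenever the $\xi_t$ are independent with densities $p_t$ supported in $[-\nu,\nu]$ and $\var p_t\le2\nu^{-5/4}$.
\end{prop}

The $\xi_t$ need not be centred or identically distributed.

Let $\eta=1/(8(C_1+1))$, and let $r_2\ge r_0$ be an integer to be chosen later. For $y\in I_{c,r}$ define
\[
W(y)=\begin{cases}1,&r<r_2,\\ e^{r/8}(e^{-r}/d(y))^\eta,&r\ge r_2.\end{cases}
\]
Give weight $W(x_\ell)$ to a step of depth $r$, and weight $1$ to a free step. By Proposition~\ref{prop-bind}(a), we can choose $r_1\ge r_2$ so large that $\Lambda(x_t)=0$ whenever $t<\min\{\ell,q\}$, and also for all $t<\tau$ when the depth is less than $r_2$. Using Proposition~\ref{prop-bind}(b) for the remaining steps, we obtain
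\begin{equation}\label{eq-weight}
1\le e^{\eta\Lambda_\tau}\le\text{the weight of the step}.
\end{equation}

Write $G_*v$ for the density of the image of $v\,dm$ under a map $G$. Define
\begin{align*}
A_{t,j}v&=\E\,(f^j_{\xi^{(t)}})_*(1_{\{\min\{\ell,q\}=j\}}v),&&0\le j\le q,\\
B_{t,c,r}v&=\E\,(f^{1+b(c,r)}_{\xi^{(t)}})_*(1_{I_{c,r}}Wv),&&r_0\le r\le R.
\end{align*}
By independence, the averaged and weighted transfer operator for steps that start at time $t$ and have length $n$ is
\[
L_{t,n}=1_{\{n=q\}}A_{t,q}+\sum B_{t+j,c,r}A_{t,j},
\]
where the sum is over all $(j,c,r)$ with $j<q$ and $j+1+b(c,r)=n$.

\begin{lemma}\label{lem-LY}
There is $C_2\ge1$, independent of $t,\nu,r_1,r_2$, such that
\[
\sum_n\var L_{t,n}v\le\tfrac12\var v+C_2|v|_1,\qquad
\sum_n|L_{t,n}v|_1\le|v|_1+C_2e^{-r_2/8}\var v.
\]
\end{lemma}

\begin{proof}
If $G$ is monotone on $a$, then $\var G_*(1_av)=\var(1_av/|G'|)$. We use the standard inequalities
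\begin{align}
\var(1_agv)&\le2({\textstyle\sup_a}|g|+\var_ag)\var v,\label{eq-V1}\\
\var(1_agv)&\le2\,{\textstyle\sup_a}|g|\var_av+\bigl(2|a|^{-1}{\textstyle\sup_a}|g|+{\textstyle\sup_a}|g'|\bigr)\int_a|v|,\label{eq-V2}
\end{align}
and the fact that the variation of an average is at most the average of the variations. From~\eqref{eq-free} and~\eqref{eq-V2},
\begin{equation}\label{eq-A}
\var A_{t,q}v\le\tfrac14\var v+C|v|_1,\qquad
\sum_{j<q}\var A_{t,j}v\le\frac4\kappa\var v+C|v|_1.
\end{equation}

We claim that, with a constant $C'$ that is also independent of $r_0$,
\begin{equation}\label{eq-B}
\var B_{t,c,r}v\le C'e^{-r/8}\var v.
\end{equation}
Let $u=\E\,(f+\xi_t)_*(1_{I_{c,r}}Wv)$, which is supported in $J_{c,r}$. If $r<R$, then on each component of $I_{c,r}$ the supremum and the variation of $W/|f'|$ are $O(e^{9r/8})$. Hence $\var u=O(e^{9r/8})\var v$ by~\eqref{eq-V1}. If $r=R$, we use instead that $u$ is the convolution of $p_t$ with $f_*(1_{I_{c,R}}Wv)$. Since $\nu>e^{-2R-2}$,
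\[
\var u\le\var p_t\;|v|_\infty\int_{I_{c,R}}W\,dm
=O(e^{5R/2}e^{-7R/8})\var v=O(e^{13R/8})\var v.
\]
In both cases $B_{t,c,r}v=\E\,G_*u$, where $G$ is as in Proposition~\ref{prop-bind}(c) and depends only on later terms of $\xi$. By~\eqref{eq-V1}, applying $G_*$ gains a factor $O(e^{-7r/4})$. This proves~\eqref{eq-B}.

We require $r_0$ to be so large that $\sum_{c\in\cC}\sum_{r\ge r_0}C'e^{-r/8}\le\kappa/16$. The first inequality of the lemma then follows from~\eqref{eq-A} and~\eqref{eq-B}. For the second, the steps of weight $1$ together contribute at most $|v|_1$. The steps of depth at least $r_2$ contribute at most $Ce^{-r_2/8}\var v$, again by~\eqref{eq-A} and~\eqref{eq-B}.
\end{proof}

\begin{pfof}{Proposition~\ref{prop-noise}}
Put $\|v\|=|v|_1+(\gamma/C_2)\var v$, and choose $r_2$ with $C_2e^{-r_2/8}\le\gamma/(2C_2)$. By Lemma~\ref{lem-LY},
\[
\sum_n\|L_{t,n}v\|\le e^\gamma\|v\|\quad\text{for every }t.
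\]
The first $n$ steps cover at least $n$ iterates. So by~\eqref{eq-weight} and independence,
\[
\E\int_Ie^{\eta\Lambda_n}\,dx
\le\sum_{\tau_1,\dots,\tau_n}\bigl|L_{\tau_1+\dots+\tau_{n-1},\tau_n}\cdots L_{\tau_1,\tau_2}L_{0,\tau_1}1_I\bigr|_1
\le e^{\gamma n}\|1_I\|\le3e^{\gamma n},
\]
as claimed.
\end{pfof}

\section{Recurrence estimates for quasi-periodic forcing}\label{sec-qp}

\subsection{The Gaussian measure}\label{sub-gauss}

\begin{lemma}\label{lem-white}
For each $j\ge1$ there is a centred stationary Gaussian trigonometric polynomial $\psi_j$ on $\T^k$, of degree $O(j2^{\rho j})$, such that for every $\theta$ the variables $\psi_j(\theta+t\omega)$, $0\le t\le2^j$, are independent standard normals.
\end{lemma}

\begin{proof}
Let $n=2^j$ and $M=\lceil(2n)^\rho/c_\omega\rceil$, and set
\[
\Phi(\theta)=\prod_{i=1}^k\Bigl(\frac{\sin\pi M\theta_i}{M\sin\pi\theta_i}\Bigr)^{2(j+1)}.
\]
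This is an even trigonometric polynomial of degree at most $(j+1)M$, with nonnegative Fourier coefficients and $\Phi(0)=1$. By~\eqref{eq-dio}, $0\le\Phi(t\omega)\le4^{-j-1}$ for $0<|t|\le2n$. Hence the matrix $(\Phi((t-u)\omega))_{|t|,|u|\le n}$ is within $\frac14$ of the identity in the $\ell^1$ operator norm. So there is a unique real vector $(b_u)_{|u|\le n}$ for which
\[
\Gamma(\theta)=\sum_{|u|\le n}b_u\Phi(\theta-u\omega)
\]
satisfies $\Gamma(t\omega)=1_{\{t=0\}}$ for $|t|\le n$, and we have $\sum_u|b_u-1_{\{u=0\}}|\le\frac13$. By uniqueness, $b_{-u}=b_u$. Therefore
\[
\hat\Gamma(l)=\hat\Phi(l)\sum_ub_u\cos(2\pi u\,l\cdot\omega)\ge0.
\]
Take $\psi_j=\sum_l\hat\Gamma(l)^{1/2}(X_l\cos2\pi l\cdot\theta+X_l'\sin2\pi l\cdot\theta)$ with independent standard normal coefficients. Its covariance function is $\Gamma$.
\end{proof}

Take the $\psi_j$ independent. Fix $\zeta\in(\beta\rho,1)$ and define
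\[
\sigma_j=\exp(-2^{\zeta j}),\qquad \psi=\sum_{j\ge1}\sigma_j\psi_j,\qquad \Psi=\sum_{j\ge1}\sigma_j\|\psi_j\|_{\Lip}.
\]
In the lemma we have $\hat\Gamma(l)\le\Gamma(0)=1$. So for each finite $N$, the $L^N$ norm of the random variable $\|\psi_j\|_\beta$ is at most $\exp(O(j^\beta2^{\beta\rho j}))$. It follows that $\sum\sigma_j\|\psi_j\|_\beta$ and $\Psi$ have finite moments of all orders. We let $\PP$ be the law of $\psi$ in $\cG_\beta$.

In particular $\E|\hat\psi(l)|^2=O(e^{-2|l|^\beta})$. Comparing covariances, the series in Remark~\ref{rmk-main}(2) has the law of $t(\phi_0+\psi)$ for some small $t>0$ and some smooth Gaussian field $\phi_0$ independent of $\psi$. That remark therefore follows from Theorem~\ref{thm-main}(b).

Let $\cF_j$ be generated by the $\psi_i$ with $i<j$, and let $\phi=\eps(\phi_0+\psi)$. Lemma~\ref{lem-white} has the following consequence.
\begin{description}
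\item[(W)] Given $\cF_j$, the variables $\phi(\theta+t\omega)$, $0\le t<2^j$, are independent Gaussians with a common standard deviation $s_j\ge\eps\sigma_j$. Their means are $\phi_j(\theta+t\omega)$, where $\phi_j=\eps(\phi_0+\sum_{i<j}\sigma_i\psi_i)$.
\end{description}

\subsection{The doubling argument}

Let $g\in\{1,3\}$ and $Q\ge2$. A sequence of Borel functions $Y_n:\R^{n-g}\to[0,\infty]$, $n\ge4$, has the \emph{$Q$-gluing property} if $Y_n$ vanishes outside $[-Q,Q]^{n-g}$ and
\begin{equation}\label{eq-glue}
\int_{\R^g}Y_{n+n'}(\xi,z,\xi')\,dz\le Q\,Y_n(\xi)Y_{n'}(\xi')
\end{equation}
for all $n,n'\ge4$, $\xi\in\R^{n-g}$ and $\xi'\in\R^{n'-g}$. Write
\[
\bar Y_n(\phi)=\int_{\T^k}Y_n\bigl(\phi(\theta),\phi(\theta+\omega),\dots,\phi(\theta+(n-g-1)\omega)\bigr)\,d\theta.
\]

\begin{prop}\label{prop-double}
There is $C_3$, depending only on $k$ and $\zeta$, with the following property. Let $(Y_n)$ have the $Q$-gluing property, let $Q^{-1}\le\eps\le1$, and put $\phi=\eps(\phi_0+\psi)$. Suppose that for some $j_0\ge3$ and $\alpha\in\R$,
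\[
\E\,\bar Y_n(\phi)\le e^{\alpha n}\quad\text{for }2^{j_0-1}\le n\le2^{j_0}.
\]
Then, outside an event of probability at most $Q^{-1}$, the inequality $\eps(\|\phi_0\|_{\Lip}+\Psi)\le Q$ implies that
\[
\bar Y_n(\phi)\le\exp\bigl\{n\bigl(\alpha+C_32^{-j_0}(\log Q+2^{\zeta j_0})\bigr)\bigr\}\quad\text{for all }n\ge2^{j_0}.
\]
\end{prop}

\begin{proof}
For $n\le2^j$, let $y_{n,j}(\theta)$ be the integral of $Y_n$ against the product Gaussian density described in (W). Put
\[
m_{n,j}=\int_{\T^k}y_{n,j}\,d\theta=\E(\bar Y_n(\phi)\,|\,\cF_j).
\]
Set $H_j=C(\log Q+2^{\zeta j})$, where $C$ is large depending on $k$ and $\zeta$.

We first show that if $\|\phi_j\|_{\Lip}\le Q$ and $n+n'\le2^j$, then
\begin{equation}\label{eq-submult}
m_{n+n',j}\le e^{H_j}m_{n,j}\,m_{n',j}.
\end{equation}
Each one-dimensional Gaussian density in (W) is bounded by $Q/\sigma_j$. Using this bound in the $g$ middle variables, and then~\eqref{eq-glue}, gives
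\[
y_{n+n',j}(\theta)\le Q(Q/\sigma_j)^3\,y_{n,j}(\theta)\,y_{n',j}(\theta+n\omega).
\]
Now let $\|\theta-\theta'\|\le r=\sigma_j^2/(2^{j+1}Q^4)$. The means attached to $\theta$ and $\theta'$ are bounded by $Q$ and differ by at most $Qr$. On the cube $[-Q,Q]^{n'-g}$, the logarithms of the two product densities therefore differ by at most $2^j\cdot4Q\cdot Qr/(2s_j^2)\le1$. Hence $y_{n',j}(\theta)\le e\,y_{n',j}(\theta')$. Averaging over $\theta'$ gives $\sup y_{n',j}\le e(2r)^{-k}m_{n',j}$, and~\eqref{eq-submult} follows.

Let $N_j$ be the set of integers in $[2^{j-1},2^j]$. Consider the inequalities
\begin{align*}
m_{n,j_0}&\le e^{H_{j_0}}e^{\alpha n}&&(n\in N_{j_0}),\\
m_{n,j+1}&\le e^{H_j}m_{n,j}&&(j\ge j_0,\ n\in N_j),\\
\bar Y_n(\phi)&\le e^{H_j}m_{n,j}&&(j\ge j_0,\ n\in N_j).
\end{align*}
We apply Markov's inequality, conditionally on $\cF_j$ in the last two lines. The probability that any of these inequalities fails is at most $\sum_j3\cdot2^je^{-H_j}\le Q^{-1}$. Suppose that all of them hold and that $\eps(\|\phi_0\|_{\Lip}+\Psi)\le Q$. Then~\eqref{eq-submult} is available for every $j$.

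Define $\alpha_{j_0}=\alpha+2^{1-j_0}H_{j_0}$ and $\alpha_{j+1}=\alpha_j+3\cdot2^{-j}H_{j+1}$. We claim that $m_{n,j}\le e^{\alpha_jn}$ for $n\in N_j$. This holds for $j=j_0$. Any $n\in N_{j+1}$ can be written $n_1+n_2$ with $n_1,n_2\in N_j$, so by induction
\[
m_{n,j+1}\le e^{H_{j+1}}m_{n_1,j+1}m_{n_2,j+1}\le e^{3H_{j+1}}e^{\alpha_jn}\le e^{\alpha_{j+1}n}.
\]
This proves the claim. Consequently $\bar Y_n(\phi)\le\exp\{n(\alpha_j+2^{1-j}H_j)\}$ for $n\in N_j$. Since $\zeta<1$, we have $\sum_{j\ge j_0}2^{-j}H_j=O(2^{-j_0}H_{j_0})$, and the result follows.
\end{proof}

\subsection{Slow recurrence for the forced map}

With $\lambda$ and $\eta$ as in Propositions~\ref{prop-exp} and~\ref{prop-noise}, fix $\gamma=\eta\lambda/48$ and the corresponding $r_1$. These constants depend only on $f$. We regard $\Lambda_n$ as a function of $(\theta,x)$ by taking $\xi_t=\phi(\theta+t\omega)$.

\begin{prop}\label{prop-rec}
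Let $\phi=\eps(\phi_0+\psi)$ and $\nu=\eps^{9/10}$. For every $N\ge1$, with probability $1-O(\eps^N)$,
\begin{equation}\label{eq-rec}
|\phi|_\infty\le\nu\quad\text{and}\quad m\{(\theta,x):\Lambda_n>\lambda n/16\}\le e^{-\gamma n}\ \text{ for all large }n.
\end{equation}
\end{prop}

\begin{proof}
Put $Y_n(\xi_0,\dots,\xi_{n-2})=\int_Ie^{\eta\Lambda_n}\,dx$ on $[-\nu,\nu]^{n-1}$, and $Y_n=0$ elsewhere. In $Y_{n+n'}$, the variable $z=\xi_{n-1}$ enters only through $x_n=f(x_{n-1})+z\in I$. Changing variables from $z$ to $x_n$ gives $\int Y_{n+n'}\,dz\le Y_nY_{n'}$. So $(Y_n)$ has the $Q$-gluing property with $g=1$ and $Q=\eps^{-N}$.

Let $j_0$ be the largest integer with $2^{\zeta j_0}\le\frac18\log\eps^{-1}$. Then $s_{j_0}\ge\eps^{9/8}=\nu^{5/4}$. The restriction to $[-\nu,\nu]$ of a Gaussian density with this standard deviation has variation at most $\nu^{-5/4}$, whatever its mean. Adding a constant on $[-\nu,\nu]$ turns it into a probability density of variation at most $2\nu^{-5/4}$. Hence (W) and Proposition~\ref{prop-noise} give $\E\,\bar Y_n(\phi)\le3e^{\gamma n}$ for $n\le2^{j_0}$.

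Apply Proposition~\ref{prop-double} with $\alpha=\gamma+2^{1-j_0}\log3$. Because $\zeta<1$, we have $2^{-j_0}\log\eps^{-1}\to0$ as $\eps\to0$. Also $\eps(\|\phi_0\|_{\Lip}+\Psi)\le\nu$ with probability $1-O(\eps^N)$, since all moments of $\Psi$ are finite. Thus with probability $1-O(\eps^N)$ we have $|\phi|_\infty\le\nu$ and
\[
\int e^{\eta\Lambda_n}\,dm\le e^{2\gamma n}\quad\text{for all }n\ge2^{j_0}.
\]
Since $\eta\lambda/16=3\gamma$, Markov's inequality gives~\eqref{eq-rec}.
\end{proof}

\section{Invariant measures and decay of correlations}\label{sec-decay}

No further randomness is used in this section. We show that~\eqref{eq-rec}, with $\nu$ small depending only on $f$, implies all the properties asserted for the forced map. The first lemma is a version of the hyperbolic times of~\cite{ABV}, and the distortion sum below is used as in~\cite{Tsujii}.

For a sequence $\xi$ bounded by $\nu$, put
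\[
Z_t(x)=1+\sum_{s=0}^{t-1}\frac{|(f_\xi^s)'(x)|}{d(x_s)}.
\]
We set $Z_t=\infty$ at the finitely many points $x$ for which $x_s\in\cC$ for some $s<t$.

\begin{lemma}\label{lem-good}
There is $A\ge1$, depending only on $f$, such that if $\Lambda_n\le\lambda n/16$, then $Z_t(x)\le A|(f_\xi^t)'(x)|$ for at least $3n/4$ of the times $t\in\{0,\dots,n-1\}$.
\end{lemma}

\begin{proof}
Call $t$ good if $\Lambda_t-\Lambda_s\le\lambda(t-s)/4$ for all $0\le s<t$. Take the largest time $t<n$ that is not good, together with an $s$ violating the inequality, and repeat with the times up to $s$. This covers the bad times by disjoint intervals $(s,t]$ of total length at most $4\Lambda_n/\lambda\le n/4$.

If $t\ge1$ is good, then Proposition~\ref{prop-exp}, applied from time $s$, gives
\[
\frac{Z_t(x)}{|(f_\xi^t)'(x)|}
\le2\sum_{s<t}\frac1{d(x_s)|(f_{\xi^{(s)}}^{t-s})'(x_s)|}
\le Ce^{2r_1}\sum_{s<t}e^{-\lambda(t-s)+2(\Lambda_t-\Lambda_s)}.
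\]
The last sum is at most $\sum_{i\ge1}e^{-\lambda i/2}$. The case $t=0$ is trivial.
\end{proof}

Next we control distortion. There is $c_0\in(0,\frac14)$ such that $|x'-x|\le c_0/Z_t(x)$ implies
\begin{equation}\label{eq-dist}
\tfrac12\le\frac{|(f_\xi^t)'(x')|}{|(f_\xi^t)'(x)|}\le2,\qquad \tfrac14\le\frac{Z_t(x')}{Z_t(x)}\le4.
\end{equation}
Indeed, suppose that the derivative ratios lie in $[\frac12,2]$ for all such $x'$ and all times up to some $s<t$. The mean value theorem then gives $\sum_{i\le s}|x_i'-x_i|/d(x_i)\le2c_0$. For small $c_0$, it follows from~\eqref{eq-nondeg} that the ratio at time $s+1$ also lies in $[\frac12,2]$, as does $d(x_s')/d(x_s)$. Induction proves~\eqref{eq-dist}.

Let $\cP_t$ consist of the maximal dyadic intervals $a\subset I$ with $|a|\sup_aZ_t\le c_0$. By~\eqref{eq-dist}, this is a partition of $I$ (mod~$0$), and
\[
c_0/8\le|a|Z_t\le c_0\quad\text{on each }a\in\cP_t.
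\]
Since $Z_{t+1}\ge Z_t$, the partition $\cP_{t+1}$ refines $\cP_t$. Call $a\in\cP_t$ \emph{large} if it contains a point where $Z_t\le A|(f_\xi^t)'|$. For a large element, \eqref{eq-dist} yields
\begin{equation}\label{eq-large}
|f_\xi^ta|\ge\delta_*:=\frac{c_0}{16A},\qquad Z_{t+1}\ge\Bigl(1+\frac1{8A}\Bigr)Z_t\ \text{ on }a.
\end{equation}

\begin{pfof}{Theorem~\ref{thm-main}}
Suppose that $\phi$ satisfies~\eqref{eq-rec}. By the Borel--Cantelli lemma, almost every $(\theta,x)$ has $\Lambda_n\le\lambda n/16$ for all large $n$. Proposition~\ref{prop-exp} then gives the lower bound $\chi=15\lambda/16$ for the exponent.

Let $G_t=\{(\theta,x):Z_t\le A|(f_\theta^t)'(x)|\}$. Each fibre of $G_t$ is covered by large elements of $\cP_t$. The image of $m|a$, for $a$ large, has density at most $2|a|/\delta_*$. Hence the measures $\frac1n\sum_{t<n}(F_\phi^t)_*(m|G_t)$ have densities bounded by $2/\delta_*$. By Lemma~\ref{lem-good}, their mass is at least $\frac34-o(1)$.

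It follows that any weak accumulation point of $\frac1n\sum_{t<n}(F_\phi^t)_*m$ is an invariant measure with nonzero absolutely continuous part. This part is itself invariant, because $F_\phi$ sends absolutely continuous measures to absolutely continuous measures. So $F_\phi$ is stochastic, and (a) follows from Proposition~\ref{prop-rec}.

Condition~\eqref{eq-rec} is Borel in $(\eps,\psi)$. Let $\mathcal E(\psi)$ be the set of $\eps\in(0,1)$ for which it fails. Then $\E\int_{\mathcal E(\psi)}\eps^{-N}d\eps<\infty$ for every $N$, which implies (b).
\end{pfof}

From now on we assume (A4).

\begin{lemma}\label{lem-cover}
There are $n_*\ge1$, $C>0$ and a smooth probability density $u_*$ such that the following holds for small $\nu$. For every $\xi$ and every interval $J\subset I$ with $|J|\ge\delta_*$, there is a probability density $u$, supported in the interior of $J$, with $\|u\|_{C^1}\le C$ and $(f_\xi^{n_*})_*u=u_*$.
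\end{lemma}

\begin{proof}
Divide $I$ into finitely many intervals $J_i$ of length at most $\delta_*/3$, so that $J$ contains one of them. Choose $n_*$ with $f^{n_*}J_i\supset J_0$ for all $i$. Pick $y$ in the interior of $J_0$ that is neither a critical value of $f^{n_*}$ nor the image of an endpoint of any $J_i$.

The interior of each $J_i$ contains a closed interval $J_i'$ on which $(f^{n_*})'\ne0$ and whose image is a neighbourhood of $y$. Let $u_*$ be supported sufficiently near $y$. For small $\nu$, the density $u=1_{J_i'}|(f_\xi^{n_*})'|\,u_*\circ f_\xi^{n_*}$ has the required properties.
\end{proof}

The next proof uses the coupling method of Young~\cite{Young}, with the partitions $\cP_t$ in place of a tower.

\begin{lemma}\label{lem-couple}
There are $C>0$ and $\vartheta\in(0,1)$, depending only on $f$, such that for small $\nu$, all $\xi$ and all Lipschitz $v$ with $\int_Iv\,dm=0$,
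\[
|(f_\xi^{n+n_*})_*v|_1\le C\|v\|_{\Lip}\bigl(\vartheta^{n/2}+m\{x:\Lambda_n>\lambda n/16\}\bigr).
\]
\end{lemma}

\begin{proof}
By approximation and scaling, it suffices to treat $v=v_1-v_2$, where the $v_i$ are $C^1$ probability densities with $|(\log v_i)'|\le1$. In particular $v_i\le e$.

Let $a\in\cP_t$ be large. Take $u$ from Lemma~\ref{lem-cover}, applied to $f_\xi^ta$ and $\xi^{(t)}$, and define $g_a=|a|\,|(f_\xi^t)'|\,u\circ f_\xi^t$ on $a$. On $a$ we have $|a||(f_\xi^t)'|\le2$, $|a|^{-1}\le CZ_t$ and $|(\log|(f_\xi^t)'|)'|\le CZ_t$. Therefore
\[
0\le g_a\le C,\qquad |g_a'|\le CZ_t,\qquad (f_\xi^{t+n_*})_*g_a=|a|u_*.
\]

Let $\kappa_1>0$ be small, and put $U_0(x,y)=v_1(x)v_2(y)$. On each rectangle $a\times a'$ with $a,a'\in\cP_t$, define
\[
U_{t+1}=U_t-\kappa_1\bigl({\textstyle\inf_{a\times a'}}U_t\bigr)\,g_a\otimes g_{a'}
\]
if both $a$ and $a'$ are large, and $U_{t+1}=U_t$ otherwise. We claim that, inside each such rectangle,
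\begin{equation}\label{eq-cone}
U_t>0,\qquad |\partial_xU_t|\le Z_t(x)U_t,\qquad |\partial_yU_t|\le Z_t(y)U_t.
\end{equation}
This holds for $t=0$, and it persists on rectangles where nothing is subtracted. On the other rectangles, $U_{t+1}\ge(1-C\kappa_1)U_t$ and $|\partial_xU_{t+1}|\le(1+C\kappa_1)Z_t(x)U_t$, and similarly in $y$. By~\eqref{eq-large}, the claim persists provided $(1+C\kappa_1)/(1-C\kappa_1)\le1+1/(8A)$. We fix $\kappa_1$ accordingly.

By~\eqref{eq-cone}, $\sup U_t\le e^{2c_0}\inf U_t\le2\inf U_t$ on each rectangle. So when both sides are large,
\[
\int_{a\times a'}U_{t+1}\le\vartheta\int_{a\times a'}U_t,\qquad \vartheta=1-\kappa_1/2.
\]
Let $T_t(x,y)$ be the number of times $s<t$ at which the elements of $\cP_s$ containing $x$ and $y$ are both large. Then $T_{t+1}$ is constant on the rectangles of time $t$. Hence $\int\vartheta^{-T_t}U_t$ is nonincreasing in $t$, and so is at most $1$. If neither $x$ nor $y$ lies in $\{\Lambda_n>\lambda n/16\}$, then $T_n\ge n/2$ by Lemma~\ref{lem-good}. Thus
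\[
\int U_n\le\vartheta^{n/2}+2e\,m\{\Lambda_n>\lambda n/16\}.
\]

Each subtracted term is sent by $f_\xi^{t+n_*}\times f_\xi^{t+n_*}$ to a multiple of $u_*\otimes u_*$. So the image of $U_0-U_n$ at time $n+n_*$ has equal marginals. It follows that $|(f_\xi^{n+n_*})_*(v_1-v_2)|_1\le2\int U_n$.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-decay}}
As before, it suffices to consider $\phi$ satisfying~\eqref{eq-rec}. By Lemma~\ref{lem-couple}, there are $c>0$, depending only on $f$, and measurable functions $\Gamma_n$ with $\int\Gamma_n\,d\theta=O(e^{-2cn})$ such that
\begin{equation}\label{eq-memory}
|(f_\theta^n)_*v|_1\le\Gamma_n(\theta)\|v\|_{\Lip}\quad\text{whenever }\int_Iv\,dm=0.
\end{equation}
Choose a smooth probability density $v_0$ supported in $(0,1)\setminus\cC$. Then the densities $(f_\theta^1)_*v_0$ are uniformly Lipschitz. Put $h^{(n)}_\theta=(f^n_{\theta-n\omega})_*v_0$. By~\eqref{eq-memory},
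\[
|h_\theta^{(n+1)}-h_\theta^{(n)}|_1\le C\,\Gamma_n(\theta-n\omega).
\]
So $h^{(n)}$ converges in $L^1(\T^k\times I)$, at rate $O(e^{-2cn})$, to a probability density $h$. This density is invariant, since $(F_\phi)_*h^{(n)}=h^{(n+1)}$.

Now apply~\eqref{eq-memory} to $v-v_0\int v\,dm$. This proves (b), with the integrable function
\[
M(\theta)=C\sum_{n\ge1}e^{cn}\bigl(\Gamma_n(\theta)+|h^{(n)}_{\theta+n\omega}-h_{\theta+n\omega}|_1\bigr).
\]

For (a), let $B=F_\phi^{-1}B$ be a Borel set. By~\eqref{eq-memory}, for almost every $\theta$ the function $1_B(\theta,\cdot)$ is orthogonal to all Lipschitz functions of mean zero, and hence is almost everywhere constant. This constant is invariant under the rotation, so $m(B)\in\{0,1\}$. It follows that every absolutely continuous invariant probability measure is ergodic and that its basin has full Lebesgue measure. In particular there is only one.
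\end{pfof}

\section{The forced standard map}\label{sec-std}

\begin{pfof}{Theorem~\ref{thm-std}}
The orbits in the fibres are the solutions in $\T$ of
\[
x_{t+1}=2x_t-x_{t-1}+K\sin2\pi x_t+\xi_t,\qquad \xi_t=\phi(\theta+t\omega).
\]
Let $V(x)=2+2\pi K\cos2\pi x$. Write $\Delta(y_1,\dots,y_n)$ for the determinant of the tridiagonal matrix with diagonal entries $V(y_i)$ and off-diagonal entries $1$. It is the upper left entry of the product of the derivative matrices $\left(\begin{smallmatrix}V(y_i)&-1\\1&0\end{smallmatrix}\right)$.

Fix $\eta\in(0,\frac12)$. Then $\int_\T|V(y)-z|^{-\eta}dy\le C_\eta K^{-\eta}$ for every $z\in\R$, where $C_\eta\ge1$. The determinant is affine in $V(y_i)$, and its slope is the product of the determinants on either side of position $i$. Hence
\begin{equation}\label{eq-det}
\int_\T|\Delta(y_1,\dots,y_n)|^{-\eta}dy_i
\le C_\eta K^{-\eta}\,|\Delta(y_1,\dots,y_{i-1})\,\Delta(y_{i+1},\dots,y_n)|^{-\eta},
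\end{equation}
where an empty determinant equals $1$.

Define
\[
Y_n(\xi_0,\dots,\xi_{n-4})=\int_{\T^2}|\Delta(x_{-1},x_0,\dots,x_{n-3})|^{-\eta}\,dx_{-1}\,dx_0
\]
on $[-K,K]^{n-3}$, and $Y_n=0$ elsewhere. In $Y_{n+n'}$, change variables from $(\xi_{n-3},\xi_{n-2},\xi_{n-1})$ to $(x_{n-2},x_{n-1},x_n)$. This map is triangular with Jacobian $1$, and it covers $\T^3$ at most $(2K+1)^3$ times. Now apply~\eqref{eq-det} to $x_{n-2}$. The remaining integral factors, giving~\eqref{eq-glue} with constant $(2K+1)^3C_\eta$. So for large $K$, the sequence $(Y_n)$ has the $Q$-gluing property with $g=3$ and $Q=K^4$.

Take $\eps=K^{-p}$ and $\phi=\eps(\phi_0+\psi)$, and fix $j_0\ge3$. The Gaussians in (W), reduced mod $1$, have densities at most $1+s_{j_0}^{-1}\le2K^p/\sigma_{j_0}$. For $n\le2^{j_0}$, the joint density of $(x_{-1},\dots,x_{n-3})$ is therefore at most $(2K^p/\sigma_{j_0})^n$. Repeated use of~\eqref{eq-det} gives
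\[
\E\,\bar Y_n(\phi)\le(2K^p/\sigma_{j_0})^n(C_\eta K^{-\eta})^{n-1}.
\]
So Proposition~\ref{prop-double} applies with $\alpha=(p-\eta+2^{1-j_0})\log K+O(1)$, where the implied constant depends on $\eta$ and $j_0$. Moreover $\|\phi_0\|_{\Lip}+\Psi\le K$ with probability $1-O(K^{-4})$. We conclude that, with probability $1-O(K^{-4})$, for all $n\ge2^{j_0}$,
\[
\int_{\T^k\times\T^2}|\Delta(x_{-1},\dots,x_{n-3})|^{-\eta}\,dm
\le\exp\bigl\{n\bigl((p-\eta+(2+4C_3)2^{-j_0})\log K+O(1)\bigr)\bigr\}.
\]

Since $\chi<1-2p$, we can choose $\eta$ close to $\frac12$, and then $j_0$ large, so that
\[
p-\eta+(2+4C_3)2^{-j_0}<-\eta\chi.
\]
For large $K$, the right side above is then at most $K^{-\eta\chi n}e^{-n}$. By Markov's inequality and the Borel--Cantelli lemma, almost every point satisfies $|\Delta(x_{-1},\dots,x_{n-3})|\ge K^{\chi n}$ for all large $n$. Hence the top exponent is at least $\chi\log K$ almost everywhere. The probability of failure, $O(K^{-4})$, is integrable in $K$, and Fubini's theorem completes the proof.
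\end{pfof}

\end{document}
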